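\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
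\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hol}{Hol}

\title{Uniqueness of the Long-Time Limit of Collapsing Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Ricci flows $(M,g(t))$ on closed manifolds of any dimension with curvature $O(t^{-1})$ and diameter $O(t^{1/2})$. We prove that $(M,t^{-1}g(t))$ converges in the Gromov--Hausdorff sense to a Riemannian orbifold as $t\to\infty$, without passing to a subsequence. Moreover, all blow-down limits are locally isometric to one expanding Ricci soliton. No stability or integrability of the limit is assumed. When the holonomy of the collapsing fibers is not semisimple, it exerts a force on the base which is not integrable in time. We control this force by a finite sequence of entropies on the time scales $\log t,\log\log t,\dots$, which are bounded because the holonomy preserves a lattice.
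\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction to Type III Ricci flow}
Let $M$ be a closed connected $n$-manifold and let $g(t)$, $t\ge1$, be a Ricci flow on $M$ with
\begin{equation}\label{e:hyp}
|\Rm(g(t))|\le K t^{-1},\qquad \diam(M,g(t))\le Kt^{1/2}.
\end{equation}
The blow-down flows $s^{-1}g(st)$ may collapse as $s\to\infty$. By Lott's compactness theorem \cite[Theorem 5.12]{Lot07}, every sequence $s_i\to\infty$ has a subsequence along which they converge to a Ricci flow on a Riemannian groupoid. We call this a \emph{blow-down limit}. It records both the Gromov--Hausdorff limit and the limit of the local geometry. The question addressed here is whether these limits depend on the subsequence.

If the flow does not collapse, the limits are Einstein, and uniqueness follows from a \L ojasiewicz--Simon inequality \cite{Sim83,Kro20}. In dimension three, Lott \cite[Theorem 1.2]{Lot10} identified the limits using the stability of the homogeneous expanders. For the types $H^2\times\R$ and $\widetilde{\mathrm{SL}}_2$, his Gromov--Hausdorff convergence is along subsequences. For the flat, Nil and Sol types he recently proved the diameter bound and full convergence \cite{Lot26}. For K\"ahler--Ricci flows with semiample canonical bundle, Gromov--Hausdorff convergence is due to Lee, Tosatti and Zhang \cite{LTZ26}.

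In general dimensions, the work known to us concerns subsequential limits. Lott \cite{Lot10} adapted the expander entropy of \cite{FIN05} to flows with abelian symmetry, and flows with nilpotent symmetry are studied in \cite{GS21,Gin24,Woo26}. Lafuente and Thompson \cite{LT25} describe the expanding solitons with nilpotent symmetry over a closed base. They show that from dimension four on these come in continuous families and need not be locally homogeneous. Thus knowing that a limit is a soliton does not determine it.

\subsection{Long-time behavior}
\begin{definition}
Two Riemannian groupoids are \emph{locally isometric} if every point of either one has a neighborhood isometric to an open subset of the other.
\end{definition}

Our main theorem answers the question in all dimensions.

\begin{theorem}\label{t:main}
Let $g(t)$ be a Ricci flow on a closed connected manifold $M$ satisfying \eqref{e:hyp}.
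\begin{enumerate}[label=(\roman*)]
\item There is a closed Riemannian orbifold $X$, possibly a point, such that
\[(M,t^{-1}g(t))\xrightarrow{GH}X\quad\text{as }t\to\infty.\]
\item The time-one slices of any two blow-down limits are locally isometric. They locally satisfy the expanding soliton equation $2\ric+g+\mathcal L_Zg=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{LT25}, Lafuente and Thompson announce forthcoming work showing that solitons describe the asymptotic behavior of flows satisfying \eqref{e:hyp}. We claim no priority for the soliton property, and we prove it because it is the first step of our argument. The new assertion in Theorem~\ref{t:main} is the independence of the subsequence.
\end{remark}

\begin{remark}
In dimension three, Theorem~\ref{t:main} shows that the hyperbolic $2$-orbifold in cases 4 and 6 of \cite[Theorem 1.2]{Lot10} is the limit of the full family $(M,t^{-1}g(t))$.
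\end{remark}

\subsection{Sketch of the proof}
Put $\tau=\log t$. We first show that, up to errors $O(e^{-c\tau})$, the flow is invariant along the fibers of a nilpotent fibration over an orbifold $B$. For this we correct the expander entropy by the $\beta$-volume of B\"ohm and Lafuente \cite{BL18,BL23}. As in \cite{Lot26}, we compare the flow with invariant flows on successive time intervals and sum the errors.

The following heuristic explains the main difficulty. For a $T^2$-bundle with unipotent holonomy, the holonomy is a class $[\alpha]\in H^1(B;\mathbb Z)$. The fibers degenerate in such a way that the energy of $\alpha$ decays like $1/\tau$. So $[\alpha]$ is invisible in every limit, but it pushes the metric of $B$ with a force that is not integrable. A \L ojasiewicz--Simon inequality at the limit cannot stop the base from drifting forever through a moduli space of solitons.

To handle this, we apply Kempf's theorem \cite{Kem78} repeatedly to the holonomy and obtain rational weights $\beta_1,\dots,\beta_J$. Such iterated filtrations, and their relation to iterated logarithms in gradient flows, are due to Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP17,HKKP18}. The general construction is due to Ib\'a\~nez N\'u\~nez \cite{IN23}; see also \cite{Lam26}. In our problem the base metric moves as well, and it is controlled only up to diffeomorphisms that may change the holonomy representation.

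We define entropies $c_0,\dots,c_J$. Each is obtained by magnifying the previous one and adding a logarithmic covolume of the fiber lattice. They play the role of the control functions in the proof of Thom's gradient conjecture \cite{KMP00}. Integrality of the holonomy is used twice at each level. A nonzero rational invariant with bounded denominator is bounded away from zero, which bounds the entropy. A bounded sequence of such invariants takes finitely many values, which allows us to apply a \L ojasiewicz inequality. At the last level, the path of base metrics has finite length.

\subsection{Organization of the paper}
Section~\ref{s:prelim} contains the invariant theory, and Section~\ref{s:collapse} recalls the collapsing theory. In Section~\ref{s:mono}, we prove the monotonicity formula and approximate the flow by invariant flows. In Section~\ref{s:entropies}, we construct the iterated entropies, assuming a gradient inequality which is proved in Section~\ref{s:gradient}. The two parts of Theorem~\ref{t:main} are proved in Sections~\ref{s:i} and~\ref{s:ii}. Appendix~\ref{s:LS} contains a \L ojasiewicz--Simon inequality with several scales.

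\medskip
\noindent\textbf{Notation}: We write $x\lesssim y$ for $x\le Cy$. For large $\tau$, set
\[\ell_0=\tau,\qquad \ell_{l}=\log\ell_{l-1},\qquad m_l=\frac{d\ell_l}{d\tau}=\frac1{\ell_0\cdots\ell_{l-1}},\qquad m_0=1.\]

\section{Preliminaries}\label{s:prelim}

\subsection{Weighted flags}
A \emph{weighted flag} $\beta$ on a vector space is a flag with a rational number $b$ attached to each graded piece. An inner product $G$ splits the flag orthogonally and turns $\beta$ into a symmetric endomorphism. Suppose that the graded pieces carry volume elements, for instance from a lattice. For $h$ preserving the flag, put
\[\psi_\beta(G)=\sum b\log\det(G|_{\gr}),\qquad \chi_\beta(h)=\prod\det(h|_{\gr})^b,\]
where the sum and product run over the graded pieces. For real $h$ we take absolute values of the determinants. The identity component of $\ker\chi_\beta$ is defined using an integral power of $\chi_\beta$. For a variation $\dot G$, viewed as an endomorphism,
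\begin{equation}\label{e:dpsi}
\dot\psi_\beta=\tr(\beta\dot G).
\end{equation}

\subsection{Kempf's theorem}
Let $H\subset\GL_k$ be a connected reductive group over $\mathbb K=\Q$ or $\R$. Let $W$ be a $\mathbb K$-representation and $y\in W(\mathbb K)$. The Zariski closure of $Hy$ contains a unique closed orbit $\cO$, which is defined over $\mathbb K$. Choose an equivariant polynomial $\mathbb K$-map $\Phi:W\to W'$ whose components generate the ideal of $\cO$. At points of $\cO$ we have $\ker d\Phi=T\cO$.

A rational multiple $\beta$ of the differential of a cocharacter of $H$ is \emph{admissible} if all $\beta$-weights of $y$ are $\ge0$ and all $\beta$-weights of $\Phi(y)$ are $\ge1$. It defines a weighted flag, whose subspaces are the sums of the eigenspaces with eigenvalue $\ge b$.

\begin{theorem}[{\cite[Theorems 3.4 and 4.2]{Kem78}}]\label{t:kempf}
If $y\notin\cO$, then $|\beta|^2=\tr\beta^2$ has an admissible minimizer defined over $\mathbb K$. The minimizers form one conjugacy class under the unipotent radical of a common parabolic subgroup, and this subgroup contains the stabilizer of $y$.
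\end{theorem}

Let $\beta$ be such a minimizer, and denote $\beta$-weight components by superscripts. Put
\begin{equation}\label{e:derived}
y'=(y^0,\Phi(y)^1)\in W\oplus W',\qquad H'=\big(Z_H(\beta)\cap\ker\chi_\beta\big)^\circ .
\end{equation}
Call two points of two representations of $H$ \emph{equivalent} if each is the image of the other under an equivariant polynomial map.

\begin{lemma}\label{l:derived}
\begin{enumerate}[label=(\roman*)]
\item The closure of $H'y'$ does not meet $W\times\{0\}$.
\item Equivalent points have the same minimizers $\beta$, and their points $y'$ are equivalent for any choices of $\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (i) fails, the Hilbert--Mumford criterion \cite[Theorem 1.4]{Kem78} gives a cocharacter $\beta'$ of $H'$ for which $y^0$ has weights $\ge0$ and $\Phi(y)^1$ has weights $\ge1$. We have $\tr(\beta\beta')=0$. For large $p$, the element $(p\beta+\beta')/(p+1)$ is then admissible and shorter than $\beta$, a contradiction.

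For (ii), let $\tilde y=\Psi(y)$ be equivalent to $y$. Then $\Psi$ is an isomorphism of the orbit closures, so it maps $\cO$ onto $\tilde\cO$. Hence $\tilde\Phi\circ\Psi=A\Phi$ for a matrix $A$ of polynomials, which can be made equivariant by the Reynolds operator. Thus any $\beta$ admissible for $y$ is admissible for $\tilde y$, and $\tilde y'=(\Psi(y^0),A(y^0)\Phi(y)^1)$. The argument is symmetric in $y$ and $\tilde y$.
\end{proof}

\subsection{The weight of a nilpotent Lie algebra}
Let $(\fn,\mu)$ be a nilpotent Lie algebra of dimension $k$ over $\mathbb K$. If $\mu\ne0$, apply Theorem~\ref{t:kempf} to $H=\GL_k$, $y=\mu$, $\cO=\{0\}$ and $\Phi=\mathrm{id}$, and call the resulting weighted flag $\beta$. If $\mu=0$, put $\beta=0$. The flag is preserved by all automorphisms. We write
\[\beta_0=I+\beta.\]
The $\beta_0$-weights of $\mu$ are nonnegative, and the part of weight zero is the bracket $\mu^1$ of $\gr\fn$. By \cite[Section 2]{Lau10}, the eigenvalues of $\beta_0$ are positive. So the flag consists of ideals, and inner automorphisms act trivially on $\gr\fn$.

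\begin{lemma}\label{l:beta}
We have $\tr(\beta\beta_0)=0$, and hence $\tr\beta_0=|\beta_0|^2$. Every real automorphism $h$ satisfies $\chi_\beta(h)=1$. An upper bound for $|\mu|_G$ gives an upper bound for $\psi_\beta(G)$.
\end{lemma}
\begin{proof}
Assume $\mu\neq0$. By Lemma~\ref{l:derived}(i), $H'\mu^1$ is bounded away from $0$. Choose $c$ with $\tr((I+c\beta)\beta)=0$. Then $I+c\beta$ is tangent to $H'$ and acts on $\mu^1$ with weight $c-1$, so $c=1$.

A block diagonal real matrix $\gamma$ with positive block determinants is $\gamma'e^{\lambda\beta}$, where $\gamma'\in H'(\R)$ and $\chi_\beta(\gamma)=e^{\lambda|\beta|^2}$. Thus $|\gamma\mu^1|\gtrsim\chi_\beta(\gamma)^{1/|\beta|^2}$. Applying this to the even powers of $\gr h$ gives $\chi_\beta(h)=1$. Applying it to an orthonormal frame gives $|\mu|^2_G\ge|\mu^1|_G^2\gtrsim e^{\psi_\beta(G)/|\beta|^2}$.
\end{proof}

\subsection{The weights of the holonomy}\label{ss:weights}
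Now let $\mathbb K=\Q$ and fix a lattice in each graded piece of $\fn$. Let $\Gamma$ be a finitely generated group of graded automorphisms of $\gr\fn$ preserving these lattices. Let $\mathfrak l$ and $\fb$ be the spaces of endomorphisms and of skew bilinear operations of degree zero on $\gr\fn$. A generating tuple $(h_1,\dots,h_p)$ of $\Gamma$, closed under inversion, gives a point
\[y_0=(h_1,\dots,h_p,\mu^1)\in W_0=\mathfrak l^p\oplus\fb.\]
Let $H_0$ be the identity component of the group of graded linear maps with $\det=\chi_\beta=1$.

Given $y_l\in W_l$ and $H_l$, let $\cO_l$ be the closed orbit in the closure of $H_ly_l$. If $y_l\notin\cO_l$, choose equations $\Phi_{l+1}$ for $\cO_l$ and a minimizer $\beta_{l+1}$, and define $y_{l+1}\in W_{l+1}$ and $H_{l+1}$ by \eqref{e:derived}. The dimension of $H_l$ decreases, so $y_J\in\cO_J$ for some $J\ge0$. We put $\beta_{J+1}=0$.

Each $\beta_l$ refines the flag constructed so far by a rational $\Gamma$-invariant flag on each graded piece. Each $H_l$ contains the special linear groups of its blocks. Thus we may take $\beta_0,\dots,\beta_J$ diagonal in one lattice basis, and they are mutually orthogonal. Different generating tuples give equivalent points $y_0$, since each generator is a word in the other tuple. By Lemma~\ref{l:derived}(ii), \emph{the same $\beta_l$ and $H_l$ serve for every generating tuple and all choices of the $\Phi_l$.}

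We write $w=(w_1,\dots,w_J)$ for weights under $(\beta_1,\dots,\beta_J)$, and order tuples lexicographically. If $\gamma\in H_l(\R)$ preserves the flag, then downward induction on $l$ shows that
\begin{equation}\label{e:lex}
\text{all weights of $\gamma y_l$ satisfy }(w_{l+1},\dots,w_J)\ge0.
\end{equation}
The component where equality holds is the \emph{graded part} of $\gamma y_l$. It is an iterated limit under $\beta_{l+1},\dots,\beta_J$, so it lies in $\cO_l(\R)$.

The next lemma contains the two uses of integrality.

\begin{lemma}\label{l:integral}
Consider a sequence of generating tuples of the same length, for which $\cO_0,\dots,\cO_{l-1}$ and $\Phi_1,\dots,\Phi_l$ do not vary. For each term let $\hat y_l=\gamma_ly_l$, where $\gamma_l\in H_l(\R)$ preserves the flag.
\begin{enumerate}[label=(\roman*)]
\item If $l\ge1$ and the first component of $\hat y_l$ is bounded, then its second component is bounded away from zero.
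\item If $\hat y_l$ is bounded, then along a subsequence $\cO_l$ is constant, and there are block diagonal $h\to1$ in $H_l(\R)$ such that the graded part of $h\hat y_l$ is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
The points $y_l$ have bounded denominators. Hence so do the values $P(\hat y_l)=P(y_l)$ of any $H_l$-invariant polynomial $P$ over $\Q$. The invariants vanishing on $W_{l-1}\times\{0\}$ form a finitely generated ideal in the ring of invariants. By Lemma~\ref{l:derived}(i), one of its generators is nonzero at $y_l$. Such a value is bounded away from zero, which proves (i).

In (ii), the generators of the ring of invariants take finitely many values, and these values determine $\cO_l$. The graded parts subconverge in the fixed locus of $\beta_{l+1},\dots,\beta_J$ on $\cO_l(\R)$. The orbits of the block diagonal subgroup are open in this locus, because they have the same tangent spaces.
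\end{proof}

\section{Collapsing of the flow}\label{s:collapse}

\subsection{The normalized flow}
From now on $g=g_\tau$ denotes $t^{-1}g(t)$, so $\partial_\tau g=-2\ric-g$. The diameter is bounded, and by Shi's estimates so are all derivatives of the curvature.

Solve the conjugate heat equation backward from the normalized volume measures at times tending to infinity. The Harnack inequality on local covers and the diameter bound show that the densities are comparable to $1/\vol(M,g_\tau)$. As in \cite{FIN05}, a subsequence converges to a solution $\nu=e^{-f}d\vol$ of mass one, defined for all large $\tau$. The function $f-\log\vol(M,g_\tau)$ and all its derivatives are bounded.

We write $\ip\cdot\cdot$ and $\|\cdot\|$ for the inner product and norm of $L^2(\nu)$. After pulling back by the flow of $-\nabla f$, the measure $\nu$ is constant and
\begin{equation}\label{e:flow}
\partial_\tau g=-S,\qquad S=2(\ric+\nabla^2f)+g.
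\end{equation}
Time derivatives are always taken in this gauge. For any variation $\dot g$ that fixes $\nu$,
\begin{equation}\label{e:W+}
\W_+=\int(R+|\nabla f|^2-f)\,d\nu\quad\text{satisfies}\quad\dot\W_+=-\tfrac12\ip S{\dot g}.
\end{equation}

\subsection{Limit flows and fibrations}
Let $FM$ be the orthonormal frame bundle; if $M$ is orientable, use oriented frames and read $SO(n)$ for $O(n)$. We use the following results of collapsing theory, which apply because of the bounds above.

\begin{theorem}[\cite{Fuk88,CFG92,Lot07}]\label{t:CFG}
\begin{enumerate}[label=(\roman*)]
\item For any $\tau_i\to\infty$, the flows $g_{\tau_i+\tau}$ subconverge smoothly to a \emph{limit flow} on a Riemannian groupoid. It carries a time-independent, locally constant sheaf $\fn$ of nilpotent Lie algebras of Killing fields. The frame bundles converge $O(n)$-equivariantly to closed Riemannian manifolds $Y_\tau$ of dimension $\dim FM-\dim\fn$, with uniform bounds on the curvature and its derivatives.
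\item Suppose that $(FM,g_\sigma)$ is equivariantly $\delta$-close to such a manifold $Y$, where $\delta$ is small in terms of the injectivity radius of $Y$. Then there is an equivariant almost Riemannian submersion $FM\to Y$ whose fibers are nilmanifolds $\Lambda\backslash N$ of diameter at most $\epsilon\lesssim\delta$. The Lie algebra $\fn$ of $N$ acts by a locally constant sheaf of vector fields, which descends to $M$. On $FM$ these fields satisfy $|\nabla^rX|\le C_r|X|$, and averaging changes $g_\sigma$ by $O(\epsilon)$ in every $C^r$ norm.
\end{enumerate}
\end{theorem}

For (ii), see \cite[Sections 2--4 and Appendix 1]{CFG92}. The derivative bounds show that averaging also changes $f$ by $O(\epsilon)$, and that the sheaves in (ii) converge to the sheaf in (i).

Let $k$ be the largest dimension of $\fn$ among all limit flows, and call a limit flow \emph{maximal} if $\dim\fn=k$. Let $\cY$ be the set of the manifolds $Y_\tau$ of the maximal limit flows. By a diagonal argument, a limit of time translates of limit flows is a limit flow. Hence $\cY$ is compact and its members cannot collapse, so their injectivity radii are bounded below.

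At each point, $\fn$ carries the quadratic form $G(X,X)=|X|^2$ and the inner product $G^F(X,X)=|X|^2+|\nabla X|^2$ coming from the frame bundle. The bracket is bounded with respect to $G^F$.

In (ii), the lattice $\Lambda$ gives a parallel volume element on $\fn$. After division by $\vol(M,g_{\tau_i})$, the resulting fiber volumes subconverge, so the holonomy of $\fn$ in a limit flow also preserves a volume element. The functions $f-\log\vol(M,g_{\tau_i})$ and the measures $\nu$ subconverge as well. On invariant functions, $\nu$ is a constant multiple of $e^{-f}(\det G^F)^{1/2}d\vol_Y$. Integration by parts for invariant tensors and formula \eqref{e:W+} pass to the limit. Since $\nu$ has mass one, on maximal limit flows and on fibrations over members of $\cY$ we have
\begin{equation}\label{e:fbound}
|f-\tfrac12\log\det G^F|\le C.
\end{equation}

\section{Monotonicity of the $\W$-functional}\label{s:mono}

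\subsection{The monotonicity formula}
In this subsection we consider either a maximal limit flow or an invariant flow on $M$. We do not yet know that $G$ is nondegenerate.

\begin{lemma}\label{l:free}
Suppose that a smooth distribution $\mathcal D$ on an open set agrees on a dense subset with the tangent spaces of the $\fn$-orbits. Then no nonzero $X\in\fn$ vanishes at a point of this open set.
\end{lemma}
\begin{proof}
Let $X(x)=0$. Then $\operatorname{ad}X$ is skew for $G^F$ at $x$ and nilpotent, so $X$ is central. Hence $Z|X|^2=0$ for every section $Z$ of $\mathcal D$. Differentiating again gives $\nabla_ZX=0$ at $x$. Since $X$ is a section of $\mathcal D$ vanishing at $x$, the image of $\nabla X$ at $x$ lies in $\mathcal D$. So the skew map $\nabla X$ has square zero at $x$. Therefore $\nabla X(x)=0$ and $X=0$.
\end{proof}

In particular, $G$ is nondegenerate on an open dense \emph{regular set}. There the weighted flag $\beta_0$ defines a symmetric $2$-tensor, which we extend by zero on the horizontal space. By Lemma~\ref{l:beta},
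\[\psi_0:=\psi_{\beta_0}(G)=\log\det G+\psi_\beta(G)\]
is a well-defined invariant function. Since $\beta_0>0$, it is a positive combination of the functions $\log\det(G|_\fa)$, where $\fa$ runs over the ideals of the flag, including $\fn$. Thus $\psi_0$ is increasing in $G$ and tends to $-\infty$ at the singular set. It is integrable because the metric and its Killing fields are real analytic.

At a regular point, choose an orthonormal basis $X_i$ of $\fn$ with $\beta_0X_i=b_iX_i$. Let $F$ be the curvature of the horizontal distribution and let $\nabla^h$ denote horizontal derivatives. Define
\begin{equation}\label{e:Theta}
\Theta=\frac12\sum_{i,p,q}(b_i-b_p-b_q)(\mu_{pq}^i)^2+\sum_{b_i>b_p}(b_i-b_p)|\nabla^hG_{ip}|^2+\frac12\sum_ib_i|F^i|^2 .
\end{equation}
Every term is nonnegative.

\begin{lemma}\label{l:bochner}
On the regular set, $\tr(\beta_0(S-\beta_0))=\Theta-\Delta_f\psi_0$, where $\Delta_f=\Delta-\nabla_{\nabla f}$.
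\end{lemma}
\begin{proof}
For an ideal $\fa$ of the flag, Bochner's formula for Killing fields gives
\[\Delta\log\det(G|_\fa)+2\sum_{X_i\in\fa}\ric(X_i,X_i)=2\sum_{X_i\in\fa}|\nabla X_i|^2-|\nabla(G|_\fa)|^2.\]
Decompose $\nabla X_i$ into blocks tangent and normal to the $\fa$-orbit. For $e$ normal and $X_i,X_p\in\fa$, we have $g(\nabla_eX_i,X_p)=\frac12\partial_eG_{ip}$. So the mixed blocks cancel the normal derivatives of $G|_\fa$. On the orbit itself $\det(G|_\fa)$ is constant. The same formula there shows that the tangential terms add up to twice the scalar curvature of the orbit, which is $-\frac12\big|\mu|_\fa\big|^2$.

Up to sign, the entries of the normal block are $\frac12\mu^i_{pq}$, $\frac12\partial_eG_{ip}$ and $\frac12F^i_{ee'}$, where $X_p,X_q\perp\fa$ and $e,e'$ are horizontal. Hence the right-hand side is \eqref{e:Theta} with $b_i=1$ for $X_i\in\fa$ and $b_i=0$ otherwise. Summing over the flag gives $\Delta\psi_0+2\tr(\beta_0\ric)=\Theta$. Finally, $2\tr(\beta_0\nabla^2f)=\nabla_{\nabla f}\psi_0$ by \eqref{e:dpsi}, and $\tr\beta_0=|\beta_0|^2$.
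\end{proof}

\begin{definition}
We set
\[\W=\W_++\frac12\int\psi_0\,d\nu,\qquad P_0=S-\beta_0,\qquad Q_0=\ip{P_0}{\beta_0}.\]
\end{definition}

By \eqref{e:dpsi} and \eqref{e:W+}, invariant variations that fix $\nu$ satisfy
\begin{equation}\label{e:gradW}
-2\dot\W=\ip{P_0}{\dot g}.
\end{equation}

\begin{theorem}[Monotonicity formula]\label{t:mono}
We have $2\frac{d}{d\tau}\W=\|P_0\|^2+Q_0$ and $Q_0\ge\int\Theta\,d\nu\ge0$. If all points are regular, then $Q_0=\int\Theta\,d\nu$. Moreover, $\W$ is bounded above in terms of the Lie algebra $\fn$ with its volume elements, the bound on $|\mu|_{G^F}$, and the bounds of Section~\ref{s:collapse}.
\end{theorem}
\begin{proof}
The identity is \eqref{e:gradW} with $\dot g=-S$. Let $\kappa$ be a smooth convex function, constant near $-\infty$, with $0\le\kappa'\le1$. Then
\[0=\int\Delta_f\kappa(\psi_0)\,d\nu\ge\int\kappa'(\psi_0)\Delta_f\psi_0\,d\nu.\]
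Insert Lemma~\ref{l:bochner} and let $\kappa'\to1$. If all points are regular, integrate Lemma~\ref{l:bochner} directly. The upper bound follows from $\psi_0\le\psi_{\beta_0}(G^F)\le\log\det G^F+C$ and \eqref{e:fbound}.
\end{proof}

\begin{corollary}\label{c:contract}
On a maximal limit flow all points are regular, and $G$ decays exponentially as $\tau\to\infty$.
\end{corollary}
\begin{proof}
Theorem~\ref{t:mono} gives $\int_0^\infty\|P_0\|^2d\tau<\infty$. Take any further limit along times tending to $+\infty$. By maximality its sheaf is the limit of $\fn$, and we may assume that the flags converge. On its regular set, $S$ equals the limit of $\beta_0$. So the smooth tensor $S$ has constant eigenvalues, and its image is a distribution as in Lemma~\ref{l:free}. Hence the further limit has no singular points.

A zero of a field of $\fn$ would persist in this limit after normalizing with $G^F$, so the original limit flow has no singular points either. Since the further limit was arbitrary, $S\ge\frac12\min_ib_i$ on the orbits for large $\tau$. Now use \eqref{e:flow}.
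\end{proof}

By compactness, $G$ and $G^F$ are uniformly comparable on maximal limit flows. The same then holds for the fibrations of Theorem~\ref{t:CFG}(ii) with $Y\in\cY$, when $\delta$ is small and $\sigma$ is large. For these, $B=Y/O(n)$ is an orbifold. We keep its isotropy groups even if they do not act effectively.

\subsection{Approximation by invariant flows}
\begin{proposition}\label{p:stages}
There are $c,L>0$ and times $\sigma_1<\sigma_2<\cdots$ with $1\le\sigma_{i+1}-\sigma_i\le L$ such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item At time $\sigma_i$ there is a fibration over a member of $\cY$ with fibers of diameter $O(e^{-c\sigma_i})$. On $[\sigma_i,\sigma_{i+1}]$, the pair $(g,f)$ is $O(e^{-c\sigma_i})$-close in every $C^r$ norm to an invariant solution of the same equations.
\item The local systems $\Lambda$ on $M$ of consecutive fibrations are isomorphic. Under this isomorphism, the two inner products $G$ at time $\sigma_{i+1}$ agree up to a factor $1+O(e^{-c\sigma_i})$.
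\end{enumerate}
\end{proposition}
\begin{proof}
Let $\delta(\sigma)$ be the equivariant distance from $(FM,g_\sigma)$ to $\cY$. If it is small, take the fibration of Theorem~\ref{t:CFG}(ii), and let $\epsilon(\sigma)$ be the largest $G$-diameter of a fiber.

\noindent\textbf{Step 1}: One interval. Average $g_\sigma$ and evolve it by the normalized Ricci flow, which preserves the sheaf of Killing fields. Solve the conjugate heat equation backward from the averaged and normalized terminal data. On an interval of bounded length, the result is $O(\epsilon(\sigma))$-close to $(g,f)$. This follows from the maximum principle and the interior estimates for the Ricci--DeTurck equation on local covers, which do not involve the injectivity radius of $M$.

There is an $L$ with the following property: if $\sigma$ is large and $\delta(\sigma)$ is small, then at some time $\sigma'\in[\sigma+1,\sigma+L]$ these fibers have diameter at most $\epsilon(\sigma)/4$. Otherwise a sequence of counterexamples would converge to a maximal limit flow contradicting Corollary~\ref{c:contract}. Also $\delta(\sigma')\to0$ as $\sigma\to\infty$ and $\epsilon(\sigma)\to0$, since any limit then has $\dim\fn\ge k$.

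\noindent\textbf{Step 2}: Comparison at time $\sigma'$. The old and the new fibration are uniformly Lipschitz and co-Lipschitz, with fibers of diameter at most a small $\epsilon$. So preimages of small balls under the two maps are alternately nested. This identifies the fundamental groups $\Lambda$ of the fibers, and hence the Lie algebras $\fn$.

Let $\exp X\in\Lambda$ and $|X|_G\le\epsilon^{1/2}$. The integral curves of $X$ in $M$ have bounded geodesic curvature, because $G$ is comparable to $G^F$. So the short geodesic loop determined by $\exp X$ has length $|X|_G(1+O(\epsilon^{1/2}))$. This holds for both fibrations. Such vectors $X$ are $O(\epsilon)$-dense in the ball of radius $\epsilon^{1/2}$. Hence the two inner products agree up to a factor $1+O(\epsilon^{1/2})$. In particular, $\epsilon(\sigma')\le\epsilon(\sigma)/2$.

\noindent\textbf{Step 3}: Iteration. Start at a late time $\sigma_1$ at which $\delta(\sigma_1)$ is very small, and put $\sigma_{i+1}=\sigma_i'$. Then $\epsilon(\sigma_i)\lesssim2^{-i}$, and both assertions follow.
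\end{proof}

\section{Iterated entropies}\label{s:entropies}
From now on, all quantities are computed on the invariant solutions of Proposition~\ref{p:stages}. The local system $\Lambda$ determines a rational Lie algebra $\fn$, the lattice spanned by $\log\Lambda$, and the holonomy group $\Gamma$ of $\gr\fn$. These do not depend on time. Let $\beta_1,\dots,\beta_J$ be the weights of Section~\ref{ss:weights}.

Their flag is invariant under $\Gamma$ and under inner automorphisms. Its $G$-orthogonal splitting makes $\beta_0,\dots,\beta_J$ into pointwise orthogonal invariant $2$-tensors on $M$ with constant eigenvalues. The functions $\psi_l=\psi_{\beta_l}(G)$ are defined using the graded lattices. For $l\ge1$, put
\[P_l=S-\sum_{i=0}^lm_i\beta_i,\qquad z_l=-\int\psi_l\,d\nu-|\beta_l|^2\ell_l.\]
By \eqref{e:dpsi}, we have $\dot z_l=\ip{P_{l-1}}{\beta_l}-m_l|\beta_l|^2$.

\begin{definition}
For constants $C_l$ to be chosen, define
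\begin{gather*}
c_0=C_0-2\W,\qquad c_l=\ell_{l-1}c_{l-1}+z_l+C_l,\\
Q_l=m_l\big(\ip{P_{l-1}}{\beta_l}-m_{l-1}c_{l-1}\big),\qquad
\zeta_j^2=\frac1{m_j^2}\Big(\|P_j\|^2+\sum_{i=0}^j|Q_i|\Big)+\ell_j^{-4}.
\end{gather*}
\end{definition}

Since $m_l\ell_{l-1}=m_{l-1}$, we have
\begin{equation}\label{e:cj}
m_jc_j=C_0-2\W+\sum_{i=1}^jm_i(z_i+C_i),
\end{equation}
and $m_l\dot c_l=m_{l-1}\dot c_{l-1}+\|P_{l-1}\|^2-\|P_l\|^2-Q_l$. By Theorem~\ref{t:mono} and induction,
\begin{equation}\label{e:dcj}
\frac{dc_j}{d\ell_j}=-\frac1{m_j^2}\Big(\|P_j\|^2+\sum_{i=0}^jQ_i\Big).
\end{equation}
The functions $f$ and $\psi_l$ have bounded oscillation. So by Proposition~\ref{p:stages}, the jump of $c_j$ at $\sigma_i$ is exponentially small in $\sigma_i$.

The following estimate is the core of the proof. It is proved in Section~\ref{s:gradient}.

\begin{theorem}[Gradient inequality]\label{t:gradient}
Let $0\le j\le J$, and suppose that $c_i\to0$ as $\tau\to\infty$ for all $i\le j$. Any sequence of times $\tau\to\infty$ with $\zeta_j\to0$ has a subsequence along which, for some $C,\theta>0$,
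\begin{align}
m_jc_j-\ip{P_j}{\beta_{j+1}}&\le Cm_j\zeta_j^{1+\theta},\label{e:K}\\
z_{j+1}&\ge-|\beta_{j+1}|^2\log(\ell_j\zeta_j)-C\qquad\text{if }j<J.\label{e:height}
\end{align}
\end{theorem}

\begin{corollary}[Finite length]\label{c:length}
We have $\int^\infty\|P_J\|\,d\tau<\infty$.
\end{corollary}
\begin{proof}
We show by induction on $j$ that $C_j$ can be chosen so that
\begin{equation}\label{e:ind}
c_j\to0,\qquad \frac{dc_j}{d\ell_j}\le-\frac12\zeta_j^2+C\ell_j^{-4}.
\end{equation}
For $j=0$, this follows from Theorem~\ref{t:mono}. Assume it holds up to $j$.

\noindent\textbf{Step 1}: Inequality \eqref{e:K} holds for all large $\tau$, with fixed $C$ and $\theta\le\frac12$. If not, there are times $\tau_p\ge p$ at which it fails with $C=p$ and $\theta=1/p$. Its left-hand side is $O(m_j(1+\zeta_j))$, so $\zeta_j(\tau_p)\to0$. This contradicts Theorem~\ref{t:gradient}.

\noindent\textbf{Step 2}: Let $I_j=\int_{\ell_j}^\infty\zeta_j^2\,d\ell_j$. By \eqref{e:ind} and the bound on the jumps,
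\begin{equation}\label{e:I}
0\le I_j\le 2c_j+C\ell_j^{-3}.
\end{equation}
Step 1 and $c_j\to0$ give $c_j\lesssim\zeta_j$. Hence $I_j^2\lesssim\zeta_j^2=-dI_j/d\ell_j$, and so $I_j\lesssim1/\ell_j$. In particular, there are arbitrarily large times with $\zeta_j\lesssim1/\ell_j$. If $j<J$, then \eqref{e:height} and \eqref{e:I} show that $c_{j+1}$ is bounded below along a subsequence of these times.

\noindent\textbf{Step 3}: Let $i\le j<J$. By definition, $m_i\zeta_i\lesssim m_{i+1}+m_{j+1}\zeta_{j+1}$. Step 1 at level $i$ gives
\[-Q_{i+1}\lesssim\ell_i^{-\theta}m_{i+1}^{1-\theta}(m_i\zeta_i)^{1+\theta}
\lesssim\ell_i^{-\theta}\big(m_{i+1}^2+m_{j+1}^2\zeta_{j+1}^2\big)
\lesssim\ell_j^{-\theta/2}m_{j+1}^2(1+\zeta_{j+1}^2).\]
Since $\ell_j=e^{\ell_{j+1}}$, formula \eqref{e:dcj} now gives the inequality in \eqref{e:ind} for $j+1$. So $c_{j+1}$ is decreasing up to summable errors. By Step 2 it converges, and we choose $C_{j+1}$ to make the limit zero. This completes the induction.

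\noindent\textbf{Step 4}: As $\beta_{J+1}=0$, Step 1 and \eqref{e:I} give $I_J\lesssim\zeta_J^{1+\theta}$. Integrating this differential inequality gives $I_J\lesssim\ell_J^{-(1+\theta)/(1-\theta)}$. The Cauchy--Schwarz inequality on dyadic intervals then gives $\int^\infty\zeta_J\,d\ell_J<\infty$. Finally, $\|P_J\|\,d\tau\le\zeta_J\,d\ell_J$.
\end{proof}

\section{The gradient inequality and integrality of the holonomy}\label{s:gradient}
In this section we prove Theorem~\ref{t:gradient}. All objects depend on the term of the given sequence of times. We pass to subsequences freely, and call an object \emph{fixed} if it is the same for all terms. For $1\le l\le j+1$, put
\[t_l=\begin{cases}m_l,&l\le j,\\ m_j\zeta_j,&l=j+1,\end{cases}\qquad\rho_l=\frac{t_l}{m_{l-1}},\qquad\eta=m_j\zeta_j^{5/4}.\]
Then $\ell_{l-1}^{-2}\le\rho_l\to0$ and $\eta\le t_l$. Also $\|P_j\|\le t_{j+1}$ and $|Q_i|\le t_{j+1}^2$ for $i\le j$. Since $\rho_i=e^{-\ell_i}$ for $i\le j$, we have
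\begin{equation}\label{e:scales}
m_i\rho_i^\theta\lesssim\eta\qquad\text{for all }1\le i\le j\text{ and }\theta>0.
\end{equation}

\subsection{Reduction to the base}\label{ss:reduction}
Let $\bar f=f-\frac12\log\det G$, so that $\nu=e^{-\bar f}d\vol_B$. By compactness, we may assume that $B$ is fixed and that $(g_B,\bar f)$ converges smoothly. By the slice theorem, we may also assume that $\operatorname{div}_{g_\infty}g_B=0$, where $g_\infty=\lim g_B$.

The graded algebra $\gr\fn$ defines a flat bundle $(V,\nabla)$ over $B$, with holonomy $\Gamma$, parallel bracket $\mu^1$ and metric $G$. The orthogonal splitting of the flag of Section~\ref{ss:weights} identifies $V$ with the associated graded flat bundle $\bar V$. We write
\[(\nabla,\mu^1)=(\bar\nabla,\bar\mu)+a,\qquad a=(a',a'')\in\Omega^1(\fu)\oplus\Omega^0(\fb^+).\]
Here $\fu\subset\mathfrak l$ and $\fb^+\subset\fb$ are the parts of weight $w>0$, viewed as flat bundles. Put $\|a\|^2=\int(|a'|^2+\frac12|a''|^2)\,d\nu$. Different weight spaces are orthogonal.

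The scalar curvature of an invariant metric is
\[R=R_B-\tfrac14\big(|\nabla^hG|^2+|F|^2+|\mu|^2\big)-\Delta_B\log\det G-\tfrac14|\nabla\log\det G|^2.\]
Integration by parts therefore gives
\begin{equation}\label{e:reduced}
-2\W=\cN(u)+\|a\|^2+O(Q_0),
\end{equation}
where $u=(g_B,\bar f,G)$, with $G$ regarded as a block diagonal metric on $\bar V$, and
\[\cN(u)=\int\Big(-2\big(R_B+|\nabla\bar f|^2-\bar f\big)+\tfrac12|\bar\nabla G|^2+\tfrac12|\bar\mu|^2-\psi_\beta(G)\Big)d\nu.\]
The remainder in \eqref{e:reduced} is the integral of the squares that occur in $\Theta$. Since $\W$ is bounded, so is $\psi_\beta(G)$.

Fix loops generating the orbifold fundamental group of $B$, closed under inversion. Their holonomies in the lattice basis form a generating tuple of $\Gamma$, and so give a point $y_0$. These points may be unbounded along the sequence. On the fiber over the basepoint, choose coordinates adapted to the orthogonal splitting in which $G$ and $G^{-1}$ are bounded. Let $\gamma$ be the block triangular matrix converting lattice coordinates to these coordinates. We can arrange that $\gamma$ has positive block determinants and, since $\psi_\beta$ is bounded, that $\chi_\beta(\gamma)=1$.

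Define $\lambda_l$ by $\chi_{\beta_l}(\gamma)=e^{-\lambda_l|\beta_l|^2}$. Let $\gamma_l$ be the part of $\gamma$ commuting with $\beta_1,\dots,\beta_l$, multiplied by $\exp\sum_{i=0}^l\lambda_i\beta_i$. Then $\gamma_l\in H_l(\R)$. We put $\hat y_l=\gamma_ly_l$ and denote its graded part by $\bar y_l$. For $l\ge1$,
\begin{equation}\label{e:recursion}
\hat y_l=\big(\hat y_{l-1}^{\,0},\ e^{\lambda_l}\Phi_l(\hat y_{l-1})^1\big),\qquad
z_l=-\int\hat\psi_l\,d\nu+|\beta_l|^2(2\lambda_l-\ell_l).
\end{equation}
The superscripts refer to $w_l$, and $\hat\psi_l$ is $\psi_{\beta_l}(G)$ computed in the new coordinates. We write $\bar y_l=(\bar y_{l-1},\bar v_l)$.

The point $\hat y_0=\gamma y_0$ is bounded, because $\nabla G$ and $\mu^1$ are bounded with respect to $G$. By Lemma~\ref{l:integral}(ii), after a small change of coordinates we may assume that $\cO_0$ and $\bar y_0$ are fixed. Then $(\bar V,\bar\nabla,\bar\mu)$ is fixed, $u$ converges smoothly, and $a$ is bounded in every $C^r$ norm.

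Next we compute derivatives. A variation of $g_B$ and of the metric on $V$ lifts to an invariant variation $\dot g$ that preserves the horizontal distribution and the eigenspaces of $\beta_0$. If $\nu$ is kept fixed, the remainder in \eqref{e:reduced} changes by $O(\int\Theta|\dot g|\,d\nu)$.

Let $\xi\in\Omega^0(\fu)$, or let $\xi$ be a linear combination of $\beta_1,\dots,\beta_J$. The variation $\dot G=\xi+\xi^*$ leaves $\cN$ unchanged, and it is equivalent to changing $a$ by $D\xi+\xi a$, where $D\xi=(-\bar\nabla\xi,\xi\bar\mu)$. So \eqref{e:gradW} gives
\begin{equation}\label{e:moment}
\ip a{D\xi+\xi a}=\ip{P_0}\xi+O\Big(\int\Theta|\xi|\,d\nu\Big).
\end{equation}
Now regard $\|a\|^2$ as a function of $u$, with the field $a$ held constant. Any variation of $u$ preserving total mass can be corrected by a Lie derivative so that it fixes $\nu$. Thus \eqref{e:gradW} and \eqref{e:dpsi} give
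\begin{equation}\label{e:gradU}
\Big\|d\Big(\cN+\|a\|^2-\sum_{i=1}^jm_i\int\hat\psi_i\,d\nu\Big)\Big\|_{H^{-r}}\lesssim t_{j+1},
\end{equation}
where $r$ is a fixed large Sobolev index.

\subsection{The harmonic part of $a$}\label{ss:harmonic}
Let $\xi_l=\beta_l+\varepsilon\beta_{l+1}+\varepsilon^2\beta_{l+2}+\cdots$. Here $\varepsilon>0$ is so small that $\xi_l$ is positive on each of the finitely many weights with $(w_l,\dots,w_J)>0$. Taking $\xi=\xi_1$ in \eqref{e:moment} gives $\|a\|^2\lesssim t_1$.

Consider the elliptic complex beginning with
\[\Omega^0(\fu)\xrightarrow{D}\Omega^1(\fu)\oplus\Omega^0(\fb^+)\xrightarrow{D}\Omega^2(\fu)\oplus\Omega^1(\fb^+),\qquad D(a',a'')=(d^{\bar\nabla}a',\bar\nabla a''+a'\bar\mu).\]
Its first cohomology $\cH$ is a fixed finite-dimensional space, graded by the weights. We identify it with the space of harmonic fields and give it the $L^2$ inner product. Let $\alpha\in\cH$ be the harmonic part of $a$.

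Since $\nabla$ is flat and $\mu^1$ is parallel, $Da$ is quadratic in $a$. By \eqref{e:moment}, $\|D^*a\|\lesssim t_{j+1}+\|a\|_{C^0}\|a\|$. The Hodge decomposition and interpolation with the $C^r$ bounds give
\begin{equation}\label{e:hodge}
\|a-\alpha\|_{C^0}+\|a\|_{C^0}^2\lesssim t_1^{3/4}.
\end{equation}
By \eqref{e:scales}, or by definition if $j=0$, we have $t_1^{5/4}\lesssim\eta$. So we may replace $a$ by $\alpha$ in \eqref{e:reduced} and \eqref{e:gradU}, with an error $O(\eta)$. Similarly, for bounded $\xi$ as in \eqref{e:moment} with $D\xi=0$,
\begin{equation}\label{e:moment2}
\ip\alpha{\xi\alpha}=\ip{P_0}\xi+O(\eta).
\end{equation}

Write $\hat y_0=\Hol(a)$, where $\Hol$ records the holonomies along the loops and the bracket at the basepoint. This is a smooth function of $a\in C^0$, with $\Hol(0)=\bar y_0$. Define the linear map
\[T_1=d\Phi_1|_{\bar y_0}\circ d\Hol|_0\quad\text{on }\cH.\]
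It is well defined, because $d\Hol(D\xi)$ is tangent to $\cO_0$. It is also injective. Indeed, suppose $d\Hol(a',a'')$ is tangent to $\cO_0$ for a closed field. By the de Rham theorem, subtracting some $D\xi$ makes $a'$ vanish and makes $a''$ vanish at the basepoint. Then $a''$ is parallel, hence zero.

\subsection{Induction on the scales}
Let $\alpha_l$ be the part of $\alpha$ with
\[w_1=\dots=w_{l-1}=1,\qquad(w_l,\dots,w_J)>0.\]
Thus $\alpha_1=\alpha$ and $\alpha_{J+1}=0$. Let $\alpha_l^<$ and $\alpha_l^>$ be the parts of $\alpha_l$ with $w_l<1$ and $w_l>1$.

Once $\cO_{l-1}$ and $\bar y_{l-1}$ are fixed, we fix $\Phi_l$. For $l\ge2$, we define a linear map on the part of $\cH$ with $w_1=\dots=w_{l-1}=1$ by
\[T_l\kappa=d\Phi_l|_{\bar y_{l-1}}(0,T_{l-1}\kappa).\]
The map $T_l$ is equivariant under the stabilizer of $\bar y_{l-1}$ in $H_{l-1}(\R)$. In particular, it preserves $(w_l,\dots,w_J)$. Once $\bar v_l$ is fixed and known to lie in the image of $T_l$, let $\bar a_l$ be the solution of $T_l\bar a_l=\bar v_l$ of least norm. Its weight is $(1,\dots,1,0,\dots,0)$, with $l$ ones.

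We prove the following statement for $i=1,\dots,j$.

\medskip
\noindent$(*)_i$\quad The coordinates can be chosen so that $\cO_i$ and $\bar y_i$ are fixed, $2\lambda_i=\ell_i$, and
\begin{enumerate}[label=(\alph*)]
\item the projection of $\alpha_i$ to $\ker T_i$ is $O(m_i^{1/2}\rho_i^{1/4})$;
\item $\alpha_i=m_i^{1/2}\bar a_i+\alpha_{i+1}+\alpha_i^>+O(m_i^{1/2}\rho_i^{1/4})$, and $\|\alpha_i^>\|^2\lesssim\eta$;
\item $\hat y_i=\bar y_i+(0,m_i^{-1/2}T_i\alpha_{i+1})+O(\rho_i^{1/4})$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{t:gradient}]
Let $1\le l\le j+1$, and assume $(*)_i$ for all $i<l$. We prove $(*)_l$ if $l\le j$, and the theorem if $l=j+1$. By (b),
\begin{equation}\label{e:decomp}
\alpha=\sum_{i<l}\big(m_i^{1/2}\bar a_i+\alpha_i^>+e_i\big)+\alpha_l,
\end{equation}
where $e_i=O(m_i^{1/2}\rho_i^{1/4})$ has weights allowed for $\alpha_i$ but not for $\alpha_{i+1}$. Let $q$ be a bounded quadratic form for which the weight spaces are orthogonal. Then \eqref{e:scales} gives
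\begin{equation}\label{e:quadratic}
q(\alpha)=\sum_{i<l}m_iq(\bar a_i)+q(\alpha_l)+O(\eta).
\end{equation}

\noindent\textbf{Step 1}: The size of $\alpha_l$. Apply \eqref{e:moment2} and \eqref{e:quadratic} with $\xi=\xi_l$. We have $\xi_l\bar a_i=0$ for $i<l$, and $\ip{P_0}{\xi_l}=O(t_l)$. Hence
\begin{equation}\label{e:size}
\|\alpha_l\|^2\lesssim t_l.
\end{equation}

\noindent\textbf{Step 2}: The \L ojasiewicz inequality for the previous scales. For $i<l$, let $E_i(u)=\|\bar a_i\|^2$. This is the minimum of a quadratic form, depending analytically on $u$, over a fixed closed affine space of $L^2$ fields. So $E_i$ is a fixed analytic function of $u$, and its derivative is computed with the minimizing field held constant. Put
\[\Omega=C_0+\cN+\sum_{1\le i<l}m_i\Big(E_i-\int\hat\psi_i\,d\nu+C_i\Big).\]
By \eqref{e:cj}, \eqref{e:reduced}, \eqref{e:recursion} and \eqref{e:quadratic},
\[m_{l-1}c_{l-1}=\Omega(u)+\|\alpha_l\|^2+O(\eta).\]
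In particular, $\Omega(u)/m_{l-1}\to0$. By \eqref{e:gradU}, \eqref{e:quadratic} and \eqref{e:size}, we have $\|d\Omega(u)\|_{H^{-r}}\lesssim t_l=m_{l-1}\rho_l$.

Add $\int|\operatorname{div}_{g_\infty}g_B|^2d\nu$ to $\cN$. This changes neither $\Omega(u)$ nor $d\Omega(u)$. For a unit covector $\varpi$, let $h^\perp$ be the restriction of $h=\dot g_B$ to $\ker\varpi$. The principal symbol of the quadratic part of the modified functional is
\[\tfrac12|h^\perp|^2-2\big(\dot{\bar f}-\tfrac12\tr h^\perp\big)^2+|h(\varpi,\cdot)|^2+\tfrac12|\dot G|^2,\]
which is nondegenerate. We remove the mass constraint by extending all functionals invariantly under the addition of constants to $\bar f$; this affects the Hessian only by terms of finite rank and of order zero. So Proposition~\ref{p:LS} applies. Since $\rho_l\ge\ell_{l-1}^{-2}$, it gives $|\Omega(u)|\lesssim t_l\rho_l^\theta$ for some $\theta\in(0,\frac14]$. Thus
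\begin{equation}\label{e:value}
m_{l-1}c_{l-1}=\|\alpha_l\|^2+O(t_l\rho_l^\theta+\eta).
\end{equation}
If $l=J+1$, this proves \eqref{e:K}. Assume from now on that $l\le J$.

\noindent\textbf{Step 3}: The projection of $\alpha_l$ to $\ker T_l$ is $O(t_l^{1/2}\rho_l^{1/2})$. For $l=1$ the kernel is zero. Let $l\ge2$, and let $\kappa\in\ker T_l$ be a unit vector of one of the weights allowed for $\alpha_l$. Then $(0,T_{l-1}\kappa)$ is tangent to $\cO_{l-1}$. So there is a bounded $\xi\in\operatorname{Lie}H_{l-1}(\R)$, of weight $(0,\dots,0,w_l,\dots,w_J)>0$, with
\[\xi\bar y_{l-2}=0,\qquad\xi\bar v_{l-1}=T_{l-1}\kappa.\]
As $\xi\bar y_0=0$, it extends to a section of $\fu$ with $D\xi=0$. By equivariance,
\[\kappa-\xi\bar a_{l-1}\in\ker T_{l-1},\qquad\xi\bar a_i\in\ker T_i\quad\text{for }i<l-1.\]

By \eqref{e:moment2}, we have $\ip\alpha{\xi\alpha}=O(t_l)$. We expand this using \eqref{e:decomp}. The vectors $\xi\alpha_l$ and $\xi\alpha_i^>$ are orthogonal to every $\bar a_p$ with $p<l$, and $\xi e_i$ is orthogonal to $\bar a_p$ for $p<i$. So \eqref{e:scales} and \eqref{e:size} give
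\[\sum_{i<l}m_i^{1/2}\ip\alpha{\xi\bar a_i}=O(t_l).\]
The terms with $i<l-1$ are $O(\eta)$ by (a). Therefore $\ip{\alpha_l}{\xi\bar a_{l-1}}=O(t_lm_{l-1}^{-1/2})$. Again by (a), $\ip{\alpha_l}{\kappa-\xi\bar a_{l-1}}=O(\eta\, m_{l-1}^{-1/2})$. Adding these gives $\ip{\alpha_l}\kappa=O(t_l^{1/2}\rho_l^{1/2})$.

\noindent\textbf{Step 4}: The weights of $\alpha_l$. Apply Taylor's formula, using \eqref{e:hodge} if $l=1$ and (c) if $l\ge2$. With \eqref{e:scales} and \eqref{e:size}, it gives
\begin{equation}\label{e:taylor}
\hat y_{l-1}=\bar y_{l-1}+O(\rho_l^{1/2}),\qquad\Phi_l(\hat y_{l-1})=m_{l-1}^{-1/2}T_l\alpha_l+O(\rho_l^{3/4}).
\end{equation}
Since $\beta_l$ is admissible, $\Phi_l(\hat y_{l-1})$ has no component with $w_l<1$. By Step 3, it follows that $\alpha_l^<=O(t_l^{1/2}\rho_l^{1/4})$. Now apply \eqref{e:moment2} and \eqref{e:quadratic} with $\xi=\beta_l$, and subtract \eqref{e:value}. We obtain
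\begin{equation}\label{e:kirwan}
\ip{P_{l-1}}{\beta_l}-m_{l-1}c_{l-1}=\ip{\alpha_l^>}{(\beta_l-1)\alpha_l^>}+O(t_l\rho_l^\theta+\eta).
\end{equation}
The first term on the right is comparable to $\|\alpha_l^>\|^2$.

\noindent\textbf{Step 5}: The lower bound from integrality. By \eqref{e:recursion} and \eqref{e:taylor}, the first component of $\hat y_l$ is bounded and the second is $O(e^{\lambda_l}\rho_l^{1/2})$. Lemma~\ref{l:integral}(i) gives $2\lambda_l\ge-\log\rho_l-C$, and so
\[z_l\ge-|\beta_l|^2\log(\ell_{l-1}\rho_l)-C.\]
If $l=j+1$, this is \eqref{e:height}, and \eqref{e:kirwan} gives \eqref{e:K}.

\noindent\textbf{Step 6}: Proof of $(*)_l$ for $l\le j$. Step 3 gives (a). The left-hand side of \eqref{e:kirwan} is $Q_l/m_l=O(\eta)$, so $\|\alpha_l^>\|^2\lesssim\eta$ by \eqref{e:scales}.

By \eqref{e:value}, $\ell_{l-1}c_{l-1}$ is bounded. Since $c_l\to0$, it follows that $z_l$ is bounded, and by \eqref{e:recursion} so is $2\lambda_l-\ell_l$. Changing coordinates by the exponential of a bounded multiple of $\beta_l$, we arrange that $2\lambda_l=\ell_l$. Then $e^{\lambda_l}=\rho_l^{-1/2}$, and \eqref{e:taylor} gives
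\begin{equation}\label{e:yl}
\hat y_l=\big(\bar y_{l-1},\ m_l^{-1/2}T_l(\alpha_l-\alpha_l^<-\alpha_l^>)\big)+O(\rho_l^{1/4}).
\end{equation}
In particular, $\hat y_l$ is bounded. By Lemma~\ref{l:integral}(ii), a further small change of coordinates makes $\cO_l$ and $\bar y_l$ fixed. Both changes are by bounded block diagonal elements of the stabilizer of $\bar y_{l-1}$ in $H_{l-1}(\R)$. They are automorphisms of all the data fixed so far, and they preserve all earlier estimates.

Finally, we split \eqref{e:yl} according to the sign of $(w_{l+1},\dots,w_J)$ and use Step 3. The negative part of $\hat y_l$ vanishes by \eqref{e:lex}, so the corresponding part of $\alpha_l$ is $O(m_l^{1/2}\rho_l^{1/4})$. The zero part of $\hat y_l$ is $\bar y_l$. Hence the fixed vector $\bar v_l$ lies in the image of $T_l$, and the corresponding part of $\alpha_l$ is $m_l^{1/2}(\bar a_l+O(\rho_l^{1/4}))$. The positive part corresponds to $\alpha_{l+1}$. This proves (b) and (c).
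\end{proof}

\section{Proof of Theorem~\ref{t:main} (i)}\label{s:i}
\begin{proof}[Proof of Theorem~\ref{t:main} (i)]
The tensors $\beta_l$ vanish on horizontal vectors. So \eqref{e:flow} gives $|\partial_\tau g_B|\le|P_J|$, while $\nu$ is constant. The orbifolds $B$ have bounded curvature and diameter, and $\bar f$ is bounded. The segment inequality \cite[Theorem 2.11]{CC96} holds on $B$ with the same proof, since minimizing geodesics between regular points avoid the singular set. It gives
\begin{equation}\label{e:segment}
\iint|\partial_\tau d_B(x,x')|\,d\nu(x)\,d\nu(x')\lesssim\int|P_J|\,d\nu\le\|P_J\|.
\end{equation}

For a Lipschitz function $\phi$ on $p\times p$ matrices, consider
\[\Xi_\phi(\tau)=\int_{M^p}\phi\big((d_{g_\tau}(x_a,x_b))_{a,b}\big)\,d\nu^{\otimes p},\]
computed on the original flow. By Proposition~\ref{p:stages}, it differs by $O(e^{-c\tau})$ from the same quantity computed on $B$. The latter has summable jumps, and by \eqref{e:segment} and Corollary~\ref{c:length} its derivative is integrable. Hence $\Xi_\phi(\tau)$ converges as $\tau\to\infty$.

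Every sequence of times has a subsequence along which $(M,g_\tau,\nu)$ converges to a closed Riemannian orbifold with a measure of positive smooth density. We have shown that all these limits have the same values of all the $\Xi_\phi$. By Gromov's reconstruction theorem \cite[$3\frac12$.5]{Gro99}, these values determine a compact metric measure space with full support up to measure-preserving isometry. So the limit $(X,\nu_X)$ is unique.
\end{proof}

\section{Proof of Theorem~\ref{t:main} (ii)}\label{s:ii}
\begin{proof}[Proof of Theorem~\ref{t:main} (ii)]
\textbf{Step 1}: The limits are solitons. By Proposition~\ref{p:stages}, every limit flow is a limit of the invariant solutions. By Theorem~\ref{t:mono}, $\|P_0\|^2+Q_0$ is integrable in $\tau$. So every limit flow satisfies $S=\beta_0$ and $\Theta=0$, with respect to the limit of the flags.

By \eqref{e:Theta}, the horizontal distribution is integrable, and along a horizontal leaf $U$ the endomorphism $\beta_0$ is a constant derivation of the limit algebra. Locally the metric is therefore $g_B+G$ on $U\times N$, with $G$ left-invariant on each fiber. The automorphisms $e^{s\beta_0/2}$ of $N$ generate a vector field $Z_0$ with $\mathcal L_{Z_0}g=\beta_0$. Thus $2\ric+g+\mathcal L_{\nabla f-Z_0}g=0$.

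\noindent\textbf{Step 2}: There are countably many limits. Consider the limit along a sequence of times. Since $\zeta_0^2$ is integrable, we may shift these times by $o(1)$ so that $\zeta_0\to0$; this does not change the limit. By Sections~\ref{ss:reduction} and~\ref{ss:harmonic} with $j=0$, we have $a\to0$. The local geometry of the limit is thus determined by $(B,g_B,\nu)$, the flat bundle $(\bar V,\bar\nabla,\bar\mu)$, and a metric $G$ which is a critical point of $\cN(g_B,\bar f,\cdot)$.

The effective orbifold underlying $(B,g_B,\nu)$ is $(X,\nu_X)$. Over it there are countably many possibilities for $B$, since $B$ is specified by finite groups and finitely many gluing data on a fixed finite atlas. For each $B$ there are countably many possible flat bundles with bracket. Indeed, $\cO_0$ is defined over $\Q$, and $\cO_0(\R)$ is a finite union of $H_0(\R)$-orbits.

Let $G$ and $Ge^\xi$ be two critical metrics. Along the path $Ge^{s\xi}$, the function $\psi_\beta$ is affine in $s$, while $\int|\bar\nabla G|^2d\nu$ and $\int|\bar\mu|^2d\nu$ are convex. So the last two are affine as well. Their second derivatives vanish only if $\bar\nabla\xi=0$ and $\xi\bar\mu=0$. Hence the two metrics differ by an automorphism of $(\bar V,\bar\nabla,\bar\mu)$.

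\noindent\textbf{Step 3}: Connectedness. Let $\phi$ be a continuous $O(n)$-invariant function of $(\Rm,\dots,\nabla^p\Rm)$. On the original flow, $\int_M\phi\,d\nu$ is a bounded continuous function of $\tau$. Its set of accumulation values is an interval, which is countable by Step 2. So it is a point.

Thus all limits have the same distribution of curvature jets of each order. Since $\nu$ has full support, the same finite jets occur in all limits, and by compactness so do the same infinite jets. The metrics are real analytic, so they are locally isometric.
\end{proof}

\appendix
\section{A \L ojasiewicz--Simon inequality with several scales}\label{s:LS}
We begin in finite dimensions, using the talweg argument of D'Acunto and Kurdyka \cite{DK06}. Here ``subanalytic'' means globally subanalytic. For an integer $p\ge2$, let $\mathcal C_p$ be the set of tuples of positive numbers $(r_1,\dots,r_j,c)$ with
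\[r_1<r_2^p,\quad\dots,\quad r_{j-1}<r_j^p,\quad r_j<c^p,\quad c<1/p.\]

\begin{lemma}\label{l:finite}
Let $\varphi_0,\dots,\varphi_j$ be analytic near a closed Euclidean ball, and put
\[F(x,r)=\sum_{i=0}^j\frac{\varphi_i(x)}{r_{i+1}\cdots r_j}.\]
There are $p$ and $\theta>0$ such that, on the ball, $|F|\le|\nabla_xF|^{1+\theta}$ whenever $(r,|F|)\in\mathcal C_p$.
\end{lemma}
\begin{proof}
We first note that a subanalytic function of $(r,c)$ with values in $[0,\infty]$ is, on some $\mathcal C_p$, identically $0$, identically $\infty$, or comparable to a monomial with rational exponents. Indeed, by the preparation theorem \cite{LR97}, the space of the variables other than $r_1$ has a finite subanalytic partition with the following property. On each piece, for $r_1$ below a positive subanalytic threshold, the function is $0$, $\infty$, or comparable to a power of $r_1$ times a subanalytic coefficient. Now apply induction on the number of variables to the indicator functions of the pieces, the threshold and the coefficient.

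By symmetry it suffices to treat $F>0$. Let $\omega(r,c)$ be the minimum of $|\nabla_xF|$ on $\{F=c\}$. If $\omega=\infty$ on some $\mathcal C_p$, there is nothing to prove. Otherwise choose a subanalytic minimizer $x(r,c)$. Differentiating $F(x(r,c),r)=c$ gives $1\le\omega|\partial_cx|$ for all but finitely many $c$. The coordinates of $x(r,\cdot)$ have a uniformly bounded number of intervals of monotonicity. Hence $\int dc/\omega$ is bounded uniformly in $r$.

In particular, $\omega$ is comparable to $c^{q_0}r_1^{q_1}\cdots r_j^{q_j}$ on some $\mathcal C_p$. The integral bound shows that the first nonzero exponent among $q_1,\dots,q_j$ cannot be positive. If it is negative, then $\omega\ge1$ after increasing $p$. If $q_1=\dots=q_j=0$, the integral bound forces $q_0<1$. In both cases the lemma follows.
\end{proof}

\begin{proposition}\label{p:LS}
Let $\cN,\varphi_1,\dots,\varphi_j$ be analytic functions on an $H^r$-neighborhood of a smooth section $u_\infty$ of a vector bundle over a closed orbifold, where $r$ is large. Suppose that the $L^2$-gradient of $\cN$ is an analytic map $H^{r'}\to H^{r'-2}$ for every $r'\ge r$, whose linearization at $u_\infty$ is elliptic up to an operator of finite rank. Put $\Omega=\cN+\sum_{i=1}^jm_i(\tau)\varphi_i$. Suppose that along a sequence we have
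\[\tau\to\infty,\quad u\to u_\infty\text{ smoothly},\quad\Omega(u)/m_j\to0,\quad\|d\Omega(u)\|_{H^{-r}}\lesssim m_j\rho,\quad\rho\to0.\]
Then $|\Omega(u)|\lesssim m_j(\rho^{1+\theta}+e^{-\theta\ell_j})$ for some $\theta>0$.
\end{proposition}
\begin{proof}
We use the Lyapunov--Schmidt reduction as in \cite{Sim83}. Put $\epsilon=m_1$ if $j\ge1$, and $\epsilon=\rho$ if $j=0$. Then $\|d\cN(u)\|_{H^{-r}}\lesssim\epsilon$, so $u_\infty$ is a critical point of $\cN$. By interpolation, $\|\nabla\cN(u)\|_{H^{r-2}}\lesssim\epsilon^{3/4}$.

Let $\mathcal K$ be the kernel of the Hessian at $u_\infty$. Near $u_\infty$, the set $\Sigma=\{\nabla\cN\in\mathcal K\}$ is an analytic graph over $\mathcal K$. There is $u'\in\Sigma$ with $u-u'\perp\mathcal K$ and $\|u-u'\|_{H^r}\lesssim\epsilon^{3/4}$. At $u'$ we have $d\cN(u-u')=0$, and $d^2\cN(u-u',v)=0$ for $v$ tangent to $\Sigma$. So Taylor's formula gives
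\[|\Omega(u)-\Omega(u')|\lesssim\epsilon^{3/2},\qquad|d(\Omega|_\Sigma)(u')|\lesssim m_j\rho+\epsilon^{3/2}.\]

Apply Lemma~\ref{l:finite} to $F=\Omega|_\Sigma/m_j$, with $r_i=m_i/m_{i-1}=e^{-\ell_i}$. Far out in the sequence, either $|F(u')|\le|\nabla F(u')|^{1+\theta}$, or $j\ge1$ and $|F(u')|\le e^{-\ell_j/p}$. It remains to note that $\epsilon^{3/2}/m_j$ equals $\rho^{3/2}$ if $j=0$, and is $O(e^{-\ell_j/4})$ if $j\ge1$.
\end{proof}

\end{document}
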